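\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amsfonts,amssymb}
\newcommand{\C}{{\mathbb C}}
\newcommand{\R}{{\mathbb R}}
\renewcommand{\P}{{\mathbb P}}
\renewcommand{\O}{{\mathcal O}}
\newcommand{\g}{{\mathfrak g}}
\newcommand{\reg}{{\mathrm{reg}}}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ad}{ad}
\newtheorem*{definition}{Definition}
\newtheorem{corollary}{Corollary}
\newtheorem{example}{Example}
\newtheorem{remark}{Remark}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{theorem}{Theorem}
\begin{document}
\title[Spaces with trivial tangent sheaf]{%
On compact complex spaces with trivial tangent sheaf:
The global Lipman--Zariski problem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We show that a compact normal complex space with trivial tangent sheaf
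is smooth, in every dimension and without a K\"ahler assumption.
We also prove a logarithmic version. Both results come from an
extension theorem for flat connections across arbitrary normal
singularities.
\end{abstract}
\maketitle

\section{Introduction}
Wang \cite{Wa} identified the connected compact complex manifolds with
trivial tangent bundle as the quotients $G/\Gamma$ of complex Lie groups
by discrete cocompact subgroups. Winkelmann \cite{W1,W2} studied
the corresponding question for the logarithmic tangent bundle of a
normal crossing divisor. In both cases the underlying space is assumed
to be smooth.

The Lipman--Zariski conjecture \cite{Li} predicted that this assumption
is superfluous for local reasons: a space with locally free tangent sheaf
should be a manifold. This is true if the singular set has codimension
at least three \cite{SS,Fl}, and for log canonical spaces
\cite{Dr,GK}. In general it is false. A singular normal affine
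surface with free tangent sheaf has recently been constructed
in \cite{OAI}.

There remains the global problem: {\em is a compact complex space with
trivial tangent sheaf smooth?} Graf \cite{Gr} proved this for surfaces,
after earlier work on algebraic varieties (see \cite{BGK} and the
references in \cite{Gr}), and the result for surfaces was extended by
Bergner and Graf \cite{BG}. In arbitrary dimension J\"order
\cite{Jo} proved smoothness if the tangent sheaf has a basis of
commuting vector fields. Bergner \cite{Be} treated logarithmic tangent
sheaves under the assumption that there is a commuting basis or that
the pair is log canonical. To our knowledge the problem was open for
non-algebraic spaces of dimension at least three. For such spaces the
Lie algebra of global vector fields need not be commutative, or even
solvable.

In this article we answer the question affirmatively in all dimensions.

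The following example shows what has to be excluded.
Let $\Gamma\subset SL_2(\R)$ be a discrete subgroup which uniformizes a
compact curve $C$ of genus $g\ge2$. Then $SL_2(\C)/\Gamma$ has a smooth
equivariant compactification whose boundary consists of two surfaces,
each ruled over a curve of genus $g$; they are $\P^1\times C$ and its
conjugate (see \cite{Gu}). The normal bundle has degree $1-g<0$ on the
curves $\{p\}\times C$. If these curves could be contracted, the result
would be a singular compact threefold with trivial tangent sheaf.

For the logarithmic version we use an observation of Winkelmann
\cite[\S\S4 and 7]{W2}. The residue of a logarithmic $1$-form along a
compact divisor is constant. Hence the differential of the form has no
poles, and this forces isotropy algebras to be central.
We apply this argument along the given divisor and find that the
Maurer--Cartan form has no poles there in the adjoint representation.
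The main work, with or without a divisor, is to show that it acquires no poles along the exceptional
curves of a resolution. These curves are compact as well, and the
residues along them determine a second Chern number, which turns out to
be zero. Riemann--Roch for symmetric powers then excludes poles.
Finally we reverse Winkelmann's implication and pass from the
holomorphy of $d\omega$ back to logarithmic poles of $\omega$.

The use of symmetric powers to study local Chern classes is taken from
Wahl \cite{Wh}. The last step, in which the forms are paired with vector
fields lifted to a resolution, is due to van Straten and Steenbrink
\cite{SS}.

\section{The main results}

\begin{theorem}\label{thm1}
Let $X$ be a connected compact normal complex space whose tangent sheaf
$T_X$ is isomorphic to $\O_X^{\dim X}$.

Then $X$ is smooth. Consequently $X\simeq G/\Gamma$ for a connected
complex Lie group $G$ and a discrete cocompact subgroup $\Gamma$.
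\end{theorem}

By a theorem of Lipman \cite{Li}, a reduced space with locally free
tangent sheaf is normal, so normality is no restriction.

In the logarithmic case there is a single obstruction, and it is
carried by the residues. The notation is explained in \S\ref{sec-log}.

\begin{theorem}\label{thm2}
Let $X$ be a connected compact normal complex space and $D$ a reduced
divisor such that $T_X(-\log D)$ is trivial. Let
$\pi:(\tilde X,\tilde D)\to(X,D)$ be the canonical resolution.

Then $X\setminus D$ is smooth, and the following are equivalent:
\begin{enumerate}
\item Every global logarithmic $1$-form on $X$ has bounded residue
along $D$.
\item The global logarithmic $1$-forms on $X$ extend to sections of
$\Omega^1_{\tilde X}(\log\tilde D)$ and trivialize this bundle.
\end{enumerate}
\end{theorem}

Thus a singular pair with bounded residues is a contraction of one of
the manifolds considered in \cite{W2}, and the contraction takes place
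inside the boundary. Condition (1) holds, for instance, if $(X,D)$ has
normal crossings at the general point of each subvariety of codimension
one in $D$.

Theorem~\ref{thm1} is a consequence of a local statement. The
commutative case of this statement is J\"order's theorem.

\begin{theorem}\label{thm3}
Let $X$ be a normal complex space. Assume that $T_X$ has a basis
$v_1,\ldots,v_n$ such that $[v_i,v_j]=\sum_kc_{ij}^kv_k$ with
constants $c_{ij}^k$.

Then $X$ is smooth.
\end{theorem}

This in turn rests on the following extension theorem. In rank one it
says that closed $1$-forms extend, which is \cite[Theorem 1.2]{Jo}.

\begin{theorem}\label{thm4}
Let $X$ be a normal complex space, $V$ a locally free sheaf on $X$ and
$\nabla$ a flat holomorphic connection on $V|_{X_\reg}$.
Let $\pi:\tilde X\to X$ be a proper modification with $\tilde X$ smooth.

Then $\pi^*\nabla$ extends to a holomorphic connection on $\pi^*V$ over
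all of $\tilde X$.
\end{theorem}

We record two further consequences.

\begin{corollary}\label{cor-pure}
Let $X$ be a normal complex space and $A$ a nowhere dense analytic
subset. Assume that $X\setminus A\simeq G/\Gamma$, where $G$ is a
connected complex Lie group and $\Gamma$ a discrete subgroup.

Then $A$ is empty or of pure codimension one.
\end{corollary}

Here the action of $G$ is not required to extend to $X$.

\begin{corollary}\label{cor-aff}
Let $X$ be a normal complex space with locally free tangent sheaf.
If the tangent bundle of $X_\reg$ has a flat torsion-free holomorphic
connection, then $X$ is smooth.
\end{corollary}

\section{Logarithmic forms}\label{sec-log}
Let $X$ be a normal complex space of pure dimension $n$ and $D$ a reduced
Weil divisor, possibly empty. The set $\Sigma=\Sing X\cup\Sing D$ has
codimension at least two in $X$. On $X\setminus\Sigma$ there are local
coordinates in which $D$ is empty or equal to $\{z_1=0\}$. In the second
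case the logarithmic tangent bundle has the frame
$z_1\partial_1,\partial_2,\ldots,\partial_n$, and its dual has the frame
$dz_1/z_1,dz_2,\ldots,dz_n$.

\begin{definition}
A {\em logarithmic vector field}, respectively a {\em logarithmic
$1$-form}, on $X$ is a section of the corresponding bundle over
$X\setminus\Sigma$. The {\em residue} of a logarithmic $1$-form is the
holomorphic function on $D\setminus\Sigma$ obtained by restricting the
coefficient of $dz_1/z_1$.
\end{definition}

In this way we obtain two coherent reflexive sheaves on $X$ which are
dual to each other. The first is denoted by $T_X(-\log D)$. For
$D=\emptyset$ it is the sheaf $T_X$ of derivations of $\O_X$.

If $X$ is compact, or after passing to a relatively compact open subset,
there is a {\em canonical resolution} $\pi:\tilde X\to X$ (see \cite{BM}).
It is a proper map from a manifold, it is biholomorphic over
$X\setminus\Sigma$, and $\tilde D=\pi^{-1}(D\cup\Sigma)$ is a divisor
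with normal crossings. Local automorphisms of $(X,D)$, and hence local
flows, lift to $\tilde X$. Therefore (see \cite[\S4]{GKK}):

{\em Every logarithmic vector field $v$ on $X$ lifts to a holomorphic
section $\tilde v$ of $T_{\tilde X}(-\log\tilde D)$.}

Forms may acquire poles on $\tilde X$, but only of finite order:

\begin{lemma}\label{mero}
Let $\pi:\tilde X\to X$ be a proper modification of a normal space by a
manifold and $F$ a vector bundle on $\tilde X$. Let $A\subset X$ be an
analytic set of codimension at least two, outside of which $\pi_*F$ is
locally free.

Then every holomorphic section of $F$ over $\tilde X\setminus\pi^{-1}(A)$
is meromorphic on $\tilde X$.
\end{lemma}
\begin{proof}
The sheaf $\pi_*F$ is coherent and torsion-free. Since $X$ is normal,
the given section extends to a section of the double dual
$(\pi_*F)^{**}$. The quotient $(\pi_*F)^{**}/\pi_*F$ is coherent and
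supported on $A$. Hence it is locally annihilated by a power of the ideal
of $A$.
\end{proof}

\section{Residues}
In this section and the next two we use the following notation:
\begin{itemize}
\item $S$ is a small representative of a normal surface germ $(S,s)$,
and $S^\circ=S\setminus\{s\}$ is smooth.
\item $\sigma:U\to S$ is a resolution which is biholomorphic over
$S^\circ$.
\item $E=\sigma^{-1}(s)$ is a curve with simple normal crossings and
with components $E_1,\ldots,E_l$.
\end{itemize}
The curves $E_j$ are compact, and the matrix $(E_i\cdot E_j)$ is negative
definite \cite{Mu}.

\begin{lemma}\label{neg}
Let $B=\sum a_jE_j$ with $a_j\in\R$. If $B\cdot E_i\ge0$ for all $i$,
then $a_j\le0$ for all $j$.
\end{lemma}
\begin{proof}
Write $B=B_+-B_-$ with $B_\pm$ effective and without common component.
Then $0\le B\cdot B_+\le B_+\cdot B_+$, hence $B_+=0$.
\end{proof}

A {\em logarithmic connection} on a holomorphic vector bundle $F$ over
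$U$ is a map $\nabla:F\to F\otimes\Omega^1_U(\log E)$ which satisfies the
Leibniz rule. It has residues $R_j\in H^0(E_j,\End F)$.
The following facts go back to Atiyah \cite{At} and Ohtsuki \cite{Oh}.
We include the proof, since $U$ is not compact.

\begin{proposition}\label{prop-res}
\begin{enumerate}
\item Every section $\eta$ of $\Omega^1_U(\log E)$ is holomorphic.
\item Let $F$ be a vector bundle on $U$ which has a logarithmic
connection with nilpotent residues. Let $\Theta$ be the curvature of a
Hermitian metric on $F$, and assume that $\Theta$ has compact support.
Then
\[
\int_U\tr(\Theta\wedge\Theta)=0.
\]
\end{enumerate}
\end{proposition}
\begin{proof}
Let $\nabla$ be any logarithmic connection on a bundle $F$, and let
$\nabla^h$ be the Chern connection of a metric $h$, with curvature
$\Theta$. In a local holomorphic frame $\nabla-\nabla^h$ is the
difference of a matrix of logarithmic forms and $h^{-1}\partial h$.
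Since $\bar\partial(dz/z)=2\pi i\,[z=0]$, we have an equation of currents
\[
\bar\partial(\nabla-\nabla^h)=2\pi i\sum_jR_j[E_j]-\Theta.
\]
Hence for every smooth $\bar\partial$-closed $(1,1)$-form $\beta$ with
compact support and with values in $\End F$,
\begin{equation}\label{eq-res}
\int_U\tr(\Theta\wedge\beta)=2\pi i\sum_j\int_{E_j}\tr(R_j\beta).
\end{equation}

For (1) we take $F=\O_U$, $\nabla=d+\eta$ and $\Theta=0$. The residue of
$\eta$ along $E_j$ is a holomorphic function on a compact connected
curve, hence a constant $r_j$. For $\beta$ we choose a curvature form of
$\O(E_i)$ with compact support. Then \eqref{eq-res} gives
$\sum_jr_jE_j\cdot E_i=0$ for all $i$. Thus all $r_j$ vanish.

For (2) we take $\beta=\Theta$, which is $\bar\partial$-closed by the
Bianchi identity. We have to show that $\int_{E_j}\tr(R_j\Theta)=0$.
As $R_j$ is holomorphic, this integral depends only on the Dolbeault
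class of $\Theta|_{E_j}$. We may therefore compute it with any smooth
connection on $F|_{E_j}$ whose $(0,1)$-part is $\bar\partial$.
The sheaves $\ker R_j^k$ are saturated, so they form a flag of subbundles
on the curve $E_j$. By a partition of unity there is such a connection
which preserves this flag. Its curvature $\Theta'$ preserves the flag,
while $R_j$ maps each step into the preceding one. Thus
$\tr(R_j\Theta')=0$.
\end{proof}

According to \cite[Lemma 2]{W2}, a logarithmic $1$-form on a compact
manifold has a holomorphic differential. Along exceptional curves there
is a converse, which is again proved by looking at a residue. For $B=E$
it is contained in \cite{SS}.

\begin{lemma}\label{converse}
Let $B\supset E$ be a curve in $U$ with simple normal crossings. Let
$\eta$ be a meromorphic $1$-form on $U$ which is a section of
$\Omega^1_U(\log B)$ outside $E$. Assume that $d\eta$ is holomorphic
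on $U$.

Then $\eta$ is a section of $\Omega^1_U(\log B)$ on all of $U$.
\end{lemma}
\begin{proof}
Let $Z=\sum q_jE_j$ be the smallest effective divisor such that $\eta$ is
a section of $\Omega^1_U(\log B)\otimes\O(Z)$. Assume $Z\ne0$. Since
$Z\cdot Z<0$, there is an $i$ with $q=q_i>0$ and $Z\cdot E_i<0$.
The residue of $\eta$ along $E_i$ is a holomorphic section of
$\O(Z)|_{E_i}$, so it vanishes.

Near a general point of $E_i=\{t=0\}$ we thus have
\[
\eta=t^{-q}\Bigl(a\,\frac{dt}t+b\,dx\Bigr)
\]
with $a,b$ holomorphic and $a(0,x)\equiv0$. By the minimality of $Z$,
the function $b(0,x)$ is not identically zero. Now
\[
d\eta=t^{-q}\bigl(-qb+t\,\partial_tb-\partial_xa\bigr)\frac{dt}t\wedge dx,
\]
and the bracket equals $-qb(0,x)$ for $t=0$. So $d\eta$ has a pole, which
is a contradiction.
\end{proof}

\section{Group theoretic preparations}
Let $\gamma_i$ denote a small positive loop around $E_i$ in
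$U\setminus E$. The next proposition is a special case of a theorem of
Kashiwara \cite{Ka}. We give a direct proof.

\begin{proposition}\label{quasi}
Let $\rho:\pi_1(U\setminus E)\to GL_N(\C)$ be a representation.

Then all eigenvalues of all $\rho(\gamma_i)$ are roots of unity.
\end{proposition}
\begin{proof}
Remove from $E_i$ small discs around the points $p$ where it meets the
other components. Let $T_i\subset U\setminus E$ be the normal circle
bundle over what remains. The fiber $\gamma_i$ is central in
$\pi_1(T_i)$. Each $p\in E_i\cap E_j$ yields a loop $\delta_p$ in $T_i$
which is freely homotopic to $\gamma_j$ in $U\setminus E$. In
$H_1(T_i)$ we have the relation (see \cite{Mu})
\[
(E_i\cdot E_i)\,\gamma_i+\sum_p\delta_p=0.
\]

Let $\ell:\C^*\to\R$ be a homomorphism of abstract groups. Let $a_i$ be
the largest value which $\ell$ takes on an eigenvalue of
$\rho(\gamma_i)$. Fix $i$, and let $W$ be the generalized eigenspace of
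an eigenvalue at which this maximum is attained. Since $\gamma_i$ is
central, $W$ is invariant under $\pi_1(T_i)$. Let $\chi$ be the
determinant of this subrepresentation. Then
\[
\ell(\chi(\gamma_i))=a_i\dim W,\qquad
\ell(\chi(\delta_p))\le a_j\dim W\quad(p\in E_i\cap E_j).
\]
The relation above gives $(\sum_ja_jE_j)\cdot E_i\ge0$. This holds for
every $i$, so $a_j\le0$ for all $j$ by lemma~\ref{neg}.

The same argument applies to $-\ell$. Hence every homomorphism
$\ell:\C^*\to\R$ vanishes on all the eigenvalues. Since $\R$ is
divisible, only the torsion elements of $\C^*$ have this property.
\end{proof}

\begin{definition}
A subgroup of $GL_N(\C)$ is {\em neat} if the eigenvalues of each of its
elements generate a torsion-free subgroup of $\C^*$.
\end{definition}

Every finitely generated subgroup of $GL_N(\C)$ has a neat subgroup of
finite index \cite[Theorem 6.11]{Ra}.

\begin{corollary}\label{unip}
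If the image of $\rho$ is neat, then all $\rho(\gamma_i)$ are unipotent.
\qed
\end{corollary}

\section{The surface case}
The following proposition is the main step.

\begin{proposition}\label{frame}
Let $F$ be a vector bundle on $U$ which has a logarithmic connection with
nilpotent residues.

Then every holomorphic frame $e_1,\ldots,e_N$ of $F$ over $U\setminus E$
extends to a frame over $U$.
\end{proposition}
\begin{proof}
By lemma~\ref{mero} the $e_i$ are meromorphic sections of $F$.
The residues have trace zero, so the induced connection on $\det F$ is
holomorphic and $\det F$ has degree zero on each $E_j$. The divisor of
$e_1\wedge\ldots\wedge e_N$ is supported on $E$ and has intersection
number zero with each $E_j$. Hence it is zero. It therefore suffices to
show that no $e_i$ has a pole.

{\em Step 1: Compactification.}
Isolated singularities are algebraic \cite[Theorem 3.8]{Ar}. After
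shrinking $S$, we may thus regard it as an open subset of a normal
projective surface $Y$ which is smooth outside $s$. Replacing $S$ by $U$,
we obtain a smooth compact surface $M$ and a map $\sigma:M\to Y$.
We use the frame $(e_i)$ to glue $F$ to the trivial bundle on
$M\setminus E$. The resulting bundle on $M$ is again denoted by $F$.
Its determinant is trivial.

Choose a Hermitian metric on $F$ for which $(e_i)$ is orthonormal outside
a compact neighbourhood of $E$ in $U$. Its curvature has compact support
in $U$. By prop.~\ref{prop-res}(2) we obtain $c_1(F)^2-2c_2(F)=0$, and
thus $c_2(F)=0$. It follows that the rational Chern classes of all
symmetric powers of $F$ vanish. By Riemann--Roch,
\begin{equation}\label{eq-rr}
\chi(M,\Sym^mF)=r_m\,\chi(M,\O_M),\qquad r_m=\binom{m+N-1}{N-1}.
\end{equation}

{\em Step 2: An upper bound.}
The monomials of degree $m$ in the $e_i$ trivialize $\Sym^mF$ outside
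$E$. Since $Y$ is normal, we obtain an exact sequence
\[
0\to\sigma_*\Sym^mF\to\O_Y^{r_m}\to Q_m\to0,
\]
in which $Q_m$ is supported at $s$. Put $p_g=\dim R^1\sigma_*\O_M$.
The Leray spectral sequence gives
\begin{align*}
\chi(M,\O_M)&=\chi(Y,\O_Y)-p_g,\\
\chi(M,\Sym^mF)&=r_m\,\chi(Y,\O_Y)-\dim Q_m-\dim R^1\sigma_*\Sym^mF.
\end{align*}
Together with \eqref{eq-rr} this yields
\begin{equation}\label{eq-upper}
\dim Q_m\le r_m\,p_g\qquad\text{for all }m.
\end{equation}

{\em Step 3: A lower bound.}
Assume that $e_1$ has a pole along $E_1$. Let $\nu$ denote the order of
vanishing along $E_1$, both for functions and for meromorphic sections of
the bundles $\Sym^kF$. Since the symmetric algebra of a vector space has
no zero divisors, we have $\nu(PP')=\nu(P)+\nu(P')$.

Fix a holomorphic frame of $F$ near a general point of $E_1$, and express
it in terms of the $e_i$. The coefficients are meromorphic, so they have
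order at least $-c$ for some integer $c\ge0$.
Let $R=\O_{S,s}$. For a homogeneous polynomial $P=\sum_af_ae^a$ of degree
$k$ in the $e_i$ with coefficients $f_a\in R$, it follows that
\begin{equation}\label{eq-comp}
\nu(f_a)\ge\nu(P)-ck\qquad\text{for all }a.
\end{equation}

Put $m=(c+2)k$ and $I_k=\{f\in R:\nu(f)\ge k\}$. Consider the linear map
\[
\Sym^k(R^N)\to Q_m,\qquad P\mapsto e_1^{(c+1)k}P.
\]
If $P$ lies in the kernel, then $e_1^{(c+1)k}P$ is a holomorphic section
of $\Sym^mF$ near $E$. Because $\nu(e_1)\le-1$, this implies
$\nu(P)\ge(c+1)k$. By \eqref{eq-comp}, all coefficients of $P$ lie in
$I_k$. Therefore
\[
\dim Q_m\ge r_k\dim R/I_k.
\]

Now $r_m/r_k=\prod_{j=1}^{N-1}\frac{m+j}{k+j}\le(c+2)^{N-1}$.
Comparing with \eqref{eq-upper}, we find
\[
\dim R/I_k\le(c+2)^{N-1}p_g\qquad\text{for all }k.
\]
This is impossible, because $R$ is infinite-dimensional and the ideals
$I_k$ form a decreasing sequence with intersection zero.
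\end{proof}

By an {\em arc} we mean a non-constant holomorphic map germ defined on
$(\C,0)$. The substitution $t\mapsto t^d$ turns a pole of order $k\ge1$
of a $1$-form into a pole of order $d(k-1)+1$. Thus it changes neither
the property of being holomorphic nor that of having at most a simple
pole.

\begin{proposition}\label{surface}
Let $\omega$ be an $N\times N$ matrix of holomorphic $1$-forms on
$S^\circ$ with $d\omega+\omega\wedge\omega=0$.

Then $\gamma^*\omega$ is holomorphic at $0$ for every arc
$\gamma:(\C,0)\to(S,s)$.
\end{proposition}
\begin{proof}
We may assume that $S^\circ$ is the product of the link of $s$ with an
interval. Then the monodromy group of the flat connection $d+\omega$ is
finitely generated, and it has a neat subgroup of finite index.
The corresponding finite covering of $S^\circ$ extends to a finite map
from a normal surface germ onto $(S,s)$, by \cite{GR}.
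After a substitution $t\mapsto t^d$ the arc $\gamma$ lifts to this germ.
We may therefore assume that the monodromy group is neat.

Choose a resolution $\sigma:U\to S$ as above. By cor.~\ref{unip} the
local monodromies around the $E_j$ are unipotent. By a theorem of Deligne
\cite[II.5.2]{De}, the flat bundle $(\O^N,d+\omega)$ on $U\setminus E$
then extends to a vector bundle $F$ on $U$ with a logarithmic connection
whose residues are nilpotent. By prop.~\ref{frame} the standard frame of
$\O^N$ is a frame of $F$ on all of $U$. The connection matrix in this
frame is $\sigma^*\omega$. Hence the entries of $\sigma^*\omega$ are
sections of $\Omega^1_U(\log E)$, and by prop.~\ref{prop-res}(1) they are
holomorphic. Since $\gamma$ lifts to $U$, the assertion follows.
\end{proof}

\section{Reduction to surfaces}
\begin{lemma}\label{slice}
Let $X$ be a normal complex space and $A$ an analytic subset of
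codimension at least two. Let $\gamma$ be an arc in $X$ with
$\gamma(0)\in A$ and $\gamma(t)\notin A$ for $t\ne0$.

Then there are a normal surface germ $(S,s)$, a holomorphic map
$\phi:S\to X$ with $\phi^{-1}(A)=\{s\}$, an arc $\gamma':(\C,0)\to(S,s)$
and a number $d\ge1$ such that $\phi(\gamma'(t))=\gamma(t^d)$.
\end{lemma}
\begin{proof}
We work with germs at $x=\gamma(0)$. Let $n=\dim X$, and let $C$ be the
image of $\gamma$. It is an irreducible curve with $C\cap A=\{x\}$.
We choose functions $h_1,\ldots,h_{n-2}$ vanishing on $C$ such that the
sets $X_k=\{h_1=\ldots=h_k=0\}$ satisfy
\[
\dim X_k=n-k,\qquad\dim(X_k\cap A)\le n-2-k.
\]
This is possible by induction and prime avoidance. Indeed, for $k<n-2$
no component of $X_k$, and no positive-dimensional component of
$X_k\cap A$, is contained in $C$.

Let $S$ be the normalization of an irreducible component of $X_{n-2}$
which contains $C$. Some curve in $S$ is mapped finitely onto $C$, so
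$\gamma(t^d)$ lifts to $S$ for a suitable $d$.
\end{proof}

\begin{proposition}\label{scalar}
Let $X$ be a normal space with a reduced divisor $D$, and let
$\pi:(\tilde X,\tilde D)\to(X,D)$ be the canonical resolution.
Let $\eta$ be a logarithmic $1$-form on $X$ such that $d(\pi^*\eta)$
extends holomorphically to $\tilde X$.

Then $\pi^*\eta$ is a section of $\Omega^1_{\tilde X}(\log\tilde D)$.
\end{proposition}
\begin{proof}
By lemma~\ref{mero} the form $\pi^*\eta$ is meromorphic. By Hartogs'
theorem it suffices to consider a general point of a component of
$\tilde D$ which lies over $\Sigma$. Choose coordinates
$(t,x_2,\ldots,x_n)$ at this point with $\tilde D=\{t=0\}$, and write
\[
\pi^*\eta=a\,dt+\sum_kb_k\,dx_k.
\]

Fix $x$ and apply lemma~\ref{slice} to $A=\Sigma$ and
$\gamma(t)=\pi(t,x)$. The image of $\phi$ is not contained in $D$,
because $\gamma(t)\notin D$ for $t\ne0$. Choose a resolution
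$\sigma:U\to S$ such that $\phi\circ\sigma$ lifts to a holomorphic map
$U\to\tilde X$ and such that $B=E\cup(\phi\circ\sigma)^{-1}(D)$ has
simple normal crossings. The pull-back of $\eta$ to $U$ is meromorphic.
It is logarithmic along $B$ outside $E$, since $\phi$ maps $S^\circ$ into
$X\setminus\Sigma$. Its differential is holomorphic, since it is pulled
back from $\tilde X$. By lemma~\ref{converse} the pull-back of $\eta$ is
logarithmic on $U$. Hence $\gamma^*\eta=a(t,x)\,dt$ has at most a simple
pole.

This holds for every $x$, so $ta$ is holomorphic. By assumption
$\partial_tb_k-\partial_{x_k}a$ is holomorphic. Therefore
$\partial_tb_k$ has at most a simple pole along $t=0$, and this implies
that $b_k$ has no pole.
\end{proof}

\section{Central residues}\label{sec-central}
Let $X$ be a normal space of dimension $n$ and $D$ a reduced divisor.
Assume that $T_X(-\log D)$ has a basis $v_1,\ldots,v_n$ whose $\C$-linear
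span $\g$ is a Lie algebra. Let $\omega_1,\ldots,\omega_n$ be the dual
basis of logarithmic $1$-forms, and put
\[
\omega=\sum_i\omega_i\otimes v_i.
\]
This $\g$-valued form satisfies $\omega(v)=v$ for $v\in\g$. Cartan's
formula gives $d\omega(v,w)=-[v,w]$ for $v,w\in\g$, that is,
\begin{equation}\label{eq-mc}
d\omega+\tfrac12[\omega,\omega]=0.
\end{equation}
Hence for every representation $\rho$ of $\g$, the matrix
$\rho(\omega)$ defines a flat connection on a trivial bundle over
$X_\reg\setminus D$.

If $X$ is compact and connected, every global basis of $T_X(-\log D)$ is
of this kind. Indeed, holomorphic functions on $X$ are then constant, so
$\g$ is the space of all global logarithmic vector fields.

The next proof is Winkelmann's argument from \cite[\S7]{W2}.

\begin{proposition}\label{central}
Assume that $X$ is compact and that the residues of the $\omega_i$ are
bounded.

Then the residue of $\omega$ along each component of $D$ is a constant
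element of the center of $\g$. In particular $\ad(\omega)$ is
holomorphic on $X_\reg$.
\end{proposition}
\begin{proof}
Let $D_j$ be a component of $D$. A bounded holomorphic function on
$D_j\setminus\Sigma$ extends to the normalization of $D_j$, which is
compact and connected. So the residue of $\omega$ along $D_j$ is a
constant $\xi\in\g$.

Near a point $p\in D_j\setminus\Sigma$ we thus have
$\omega=\xi\,dz_1/z_1+\theta$ with $\theta$ holomorphic. It follows that
$d\omega$ is holomorphic near $p$. Moreover $\omega(z_1\partial_1)$ and
$\omega(\xi)$ both take the value $\xi$ at $p$. Hence $z_1\partial_1$ and
$\xi$ agree at $p$ as sections of the logarithmic tangent bundle. In
particular the vector field $\xi$ vanishes at $p$. For $w\in\g$ the
constant function $d\omega(\xi,w)=-[\xi,w]$ therefore vanishes at $p$.
Thus $\xi$ is central.

Consequently $\ad(\omega)$ is holomorphic on $X\setminus\Sigma$. By
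Hartogs' theorem it is holomorphic on $X_\reg$.
\end{proof}

\begin{example}
Let $D\subset\P^2$ be the union of a smooth conic and a tangent line.
The stabilizer of $D$ has an open orbit, and its Lie algebra $\g$ is
two-dimensional and not commutative. The exterior product of two
generators of $\g$ is a non-zero section of $\O(3)$ which vanishes on the
cubic $D$. Hence these generators trivialize $T_{\P^2}(-\log D)$.
The residue of $\omega$ vanishes nowhere and $\g$ has trivial center, so
the residues are unbounded. Thus condition (1) of theorem~\ref{thm2} can
fail.
\end{example}

\section{Proofs for the theorems}
\begin{proof}[Proof of theorem~\ref{thm4}]
The statement is local on $X$. We may therefore assume that $V$ is
trivial and that $\nabla=d+\omega$, where $\omega$ is a matrix of
holomorphic $1$-forms on $X_\reg$ with $d\omega+\omega\wedge\omega=0$.
By lemma~\ref{mero} the form $\pi^*\omega$ is meromorphic on $\tilde X$.
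By Hartogs' theorem it suffices to exclude poles at points where
$\pi^{-1}(\Sing X)$ is a smooth hypersurface $\{t=0\}$. Near such a
point we write
\[
\pi^*\omega=a\,dt+\sum_kb_k\,dx_k.
\]

Fix $x$ and apply lemma~\ref{slice} to $A=\Sing X$ and
$\gamma(t)=\pi(t,x)$. The matrix $\phi^*\omega$ satisfies the assumptions
of prop.~\ref{surface}. Hence $\gamma^*\omega=a(t,x)\,dt$ is holomorphic
at $t=0$. As $x$ is arbitrary, $a$ is holomorphic.

Flatness gives
\[
\partial_tb_k=\partial_{x_k}a-[a,b_k].
\]
If $b_k$ had a pole of order $q\ge1$ along $t=0$, then the left side
would have a pole of order $q+1$ and the right side a pole of order at
most $q$. So all $b_k$ are holomorphic.
\end{proof}

\begin{remark}
Theorem~\ref{thm4} does not hold for reflexive sheaves. The non-trivial
rank one local system on the regular part of $\C^2/\{\pm1\}$ does not
extend to a resolution. Flatness is also needed: by the argument in the
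next proof, the surface of \cite{OAI} carries a $1$-form $\eta$ which has
a pole on a resolution, and then $d+\eta$ does not extend.
\end{remark}

\begin{proof}[Proof of theorem~\ref{thm3}]
We use the notation of \S\ref{sec-central} with $D=\emptyset$. After
shrinking $X$, let $\pi:\tilde X\to X$ be the canonical resolution. Then
$\tilde D=\pi^{-1}(\Sing X)$ is a divisor.

By Ado's theorem $\g$ has a faithful finite-dimensional representation
$\rho$. By theorem~\ref{thm4} the matrix $\pi^*\rho(\omega)$ is
holomorphic on $\tilde X$. Since $\rho$ is injective, every
$\pi^*\omega_i$ is holomorphic.

The lifted vector fields $\tilde v_j$ are holomorphic, and the identity
$\pi^*\omega_i(\tilde v_j)=\delta_{ij}$ holds on all of $\tilde X$ by
continuity. So the $\tilde v_j$ span the tangent space at every point of
$\tilde X$. On the other hand they are tangent to $\tilde D$. Hence
$\tilde D$ is empty, and $X$ is smooth.
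\end{proof}

\begin{proof}[Proof of theorem~\ref{thm1}]
As noted in \S\ref{sec-central}, a global basis of $T_X$ spans a Lie
algebra. Therefore $X$ is smooth by theorem~\ref{thm3}. The last
assertion is Wang's theorem \cite{Wa}.
\end{proof}

\begin{proof}[Proof of theorem~\ref{thm2}]
Let $\g$ and $\omega$ be as in \S\ref{sec-central}. Theorem~\ref{thm3}
shows that $X\setminus D$ is smooth.

Assume (1). By prop.~\ref{central} the flat connection $d+\ad(\omega)$ is
holomorphic on $X_\reg$. By theorem~\ref{thm4} the form
$\pi^*\ad(\omega)$ is holomorphic on $\tilde X$. In other words,
$\pi^*\omega$ is holomorphic modulo the center $\mathfrak z$ of $\g$.
The Lie bracket factors through $\g/\mathfrak z\times\g/\mathfrak z$.
Hence \eqref{eq-mc} implies that $d(\pi^*\omega)$ is holomorphic on
$\tilde X$.

By prop.~\ref{scalar} each $\pi^*\omega_i$ is now a section of
$\Omega^1_{\tilde X}(\log\tilde D)$. The lifts $\tilde v_j$ are sections
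of the dual bundle, and $\pi^*\omega_i(\tilde v_j)=\delta_{ij}$.
Therefore the $\pi^*\omega_i$ form a frame at every point. They span the
space of global logarithmic $1$-forms on $X$, so (2) holds.

Conversely, assume (2). Then the residues of the global logarithmic
$1$-forms extend holomorphically to the normalization of the strict
transform of $D$. This space is compact, so they are bounded.
\end{proof}

\begin{proof}[Proof of corollary~\ref{cor-pure}]
Otherwise there is a point $x\in A$ with a neighbourhood $W$ in which $A$
has codimension at least two. The fundamental vector fields of the
$G$-action on $G/\Gamma$ are complete. They form a Lie algebra $\g$, and
a basis of $\g$ trivializes the tangent bundle of $G/\Gamma$.
This frame extends to $W_\reg$. It remains a frame there, since its
determinant cannot vanish on a non-empty set of codimension two. So it is
a basis of $T_W$, and $W$ is smooth by theorem~\ref{thm3}.

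The local flows of the elements of $\g$ move $x$ to all nearby points.
Hence there is an integral curve $c:[0,1]\to W$ of an element of $\g$
with $c(0)\notin A$ and $c(1)=x$. Let $t_0$ be the first time at which
$c$ meets $A$. By completeness $c(t)$ converges to a point of
$X\setminus A$ as $t\to t_0$ from below. This is a contradiction.
\end{proof}

\begin{proof}[Proof of corollary~\ref{cor-aff}]
Let $P\to X$ be the frame bundle of the locally free sheaf $T_X$. It is a
normal space, and $P_\reg$ is the frame bundle of $X_\reg$.
The tautological form and the connection form combine to a $1$-form on
$P_\reg$ with values in the Lie algebra of the affine group. This form is
an isomorphism on each tangent space. It satisfies \eqref{eq-mc}, because
curvature and torsion vanish. The dual vector fields are therefore a
basis of $T_P$ with constant structure coefficients. By
theorem~\ref{thm3} the space $P$ is smooth, and hence so is $X$.
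\end{proof}

\begin{thebibliography}{OAI}
\bibitem[Ar]{Ar} M. Artin: Algebraic approximation of structures over
complete local rings. Publ. Math. IH\'ES 36 (1969), 23--58.
\bibitem[At]{At} M. F. Atiyah: Complex analytic connections in fibre
bundles. Trans. Amer. Math. Soc. 85 (1957), 181--207.
\bibitem[Be]{Be} H. Bergner: On the Lipman--Zariski conjecture for
logarithmic vector fields on log canonical pairs. arXiv:1712.04052.
\bibitem[BG]{BG} H. Bergner, P. Graf: The Lipman--Zariski conjecture in
genus one higher. arXiv:1901.06009.
\bibitem[BM]{BM} E. Bierstone, P. Milman: Canonical desingularization in
characteristic zero by blowing up the maximum strata of a local
invariant. Invent. Math. 128 (1997), 207--302.
\bibitem[BGK]{BGK} I. Biswas, R. V. Gurjar, S. U. Kolte: On the
Zariski--Lipman conjecture for normal algebraic surfaces.
arXiv:1403.5613.
\bibitem[De]{De} P. Deligne: \'Equations diff\'erentielles \`a points
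singuliers r\'eguliers. Lecture Notes in Math. 163, Springer, 1970.
\bibitem[Dr]{Dr} S. Druel: The Zariski--Lipman conjecture for log
canonical spaces. arXiv:1301.5910.
\bibitem[Fl]{Fl} H. Flenner: Extendability of differential forms on
non-isolated singularities. Invent. Math. 94 (1988), 317--326.
\bibitem[Gr]{Gr} P. Graf: The Lipman--Zariski conjecture in low genus.
arXiv:1801.05753.
\bibitem[GK]{GK} P. Graf, S. Kov\'acs: An optimal extension theorem for
$1$-forms and the Lipman--Zariski conjecture. Doc. Math. 19 (2014),
815--830.
\bibitem[GR]{GR} H. Grauert, R. Remmert: Komplexe R\"aume. Math. Ann. 136
(1958), 245--318.
\bibitem[GKK]{GKK} D. Greb, S. Kebekus, S. Kov\'acs: Extension theorems
for differential forms and Bogomolov--Sommese vanishing on log canonical
varieties. Compos. Math. 146 (2010), 193--219.
\bibitem[Gu]{Gu} A. Guillot: Sur les \'equations d'Halphen et les actions
de $SL_2(\C)$. Publ. Math. IH\'ES 105 (2007), 221--294.
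\bibitem[Jo]{Jo} C. J\"order: A weak version of the Lipman--Zariski
conjecture. arXiv:1311.5141.
\bibitem[Ka]{Ka} M. Kashiwara: Quasi-unipotent constructible sheaves.
J. Fac. Sci. Univ. Tokyo Sect. IA Math. 28 (1981), 757--773.
\bibitem[Li]{Li} J. Lipman: Free derivation modules on algebraic
varieties. Amer. J. Math. 87 (1965), 874--898.
\bibitem[Mu]{Mu} D. Mumford: The topology of normal singularities of an
algebraic surface and a criterion for simplicity. Publ. Math. IH\'ES 9
(1961), 5--22.
\bibitem[Oh]{Oh} M. Ohtsuki: A residue formula for Chern classes
associated with logarithmic connections. Tokyo J. Math. 5 (1982), 13--21.
\bibitem[OAI]{OAI} OpenAI: A singular normal affine surface with free
tangent sheaf. Preprint, September 2026, github.com/openai/math.
\bibitem[Ra]{Ra} M. S. Raghunathan: Discrete subgroups of Lie groups.
Springer, 1972.
\bibitem[SS]{SS} D. van Straten, J. Steenbrink: Extendability of
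holomorphic differential forms near isolated hypersurface singularities.
Abh. Math. Sem. Univ. Hamburg 55 (1985), 97--110.
\bibitem[Wh]{Wh} J. Wahl: Second Chern class and Riemann--Roch for vector
bundles on resolutions of surface singularities. Math. Ann. 295 (1993),
81--110.
\bibitem[Wa]{Wa} H.-C. Wang: Complex parallisable manifolds. Proc. Amer.
Math. Soc. 5 (1954), 771--776.
\bibitem[W1]{W1} J. Winkelmann: On manifolds with trivial logarithmic
tangent bundle. Osaka J. Math. 41 (2004), 473--484.
\bibitem[W2]{W2} J. Winkelmann: On manifolds with trivial logarithmic
tangent bundle: The non-K\"ahler case. arXiv:math/0511462v1.
\end{thebibliography}
\end{document}
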